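\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\To}{\mathring{\mathcal{T}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
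\newcommand{\m}{\mathfrak{m}}
\newcommand{\Vt}{\widetilde{V}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\Rh}{\widehat{R}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\eu}{eu}

\title{The Deligne-Langlands correspondence\\ for Kac-Moody groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

The Deligne-Langlands correspondence describes, in terms of the dual group, the irreducible modules over the Iwahori-Hecke algebra of a split reductive $p$-adic group. It was proved in 1987 by David Kazhdan and George Lusztig \cite{KL} and extended to all root data by Mark Reeder \cite{Reeder}. The composition factors of the standard modules are given by intersection cohomology \cite{CG}. In \cite{BK}, Alexander Braverman and David Kazhdan put forward a Langlands correspondence for Kac-Moody groups as the long-term goal of the subject. Its foundations are now available. The finiteness theorems of \cite{BGKP}, \cite{GR} and \cite{H17} give a meaning to the Gindikin-Karpelevich formula and to the Satake isomorphism, and the Iwahori-Hecke algebra was constructed in \cite{BKP} and \cite{BPGR}. In affine type this algebra is essentially the double affine Hecke algebra, whose irreducible weight modules were classified by \'Eric Vasserot \cite{Vas} away from roots of unity. Here we treat all types.

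Let $\mathbf G$ be a split Kac-Moody group over a non-archimedean local field whose residue field has $q$ elements, and let $Y$ be its cocharacter lattice. Its Kac-Moody matrix is arbitrary and need not be symmetrizable. Let $G$ be the dual Kac-Moody group over $\C$, with Lie algebra $\g$, torus $T=\Hom(Y,\C^*)$, Borel subgroup $B$, Weyl group $W$ and flag variety $\B=G/B$. Let $\n\subset\g$ be the sum of the positive root spaces. Let $\HH$ be the Iwahori-Hecke algebra of $\mathbf G$, in its Bernstein-Lusztig form. It contains the algebra $\C[Y]$ of functions on $T$. The \textit{weights} of an $\HH$-module are the eigenvalues of $\C[Y]$ in it. The \textit{principal series} of $s\in T$ is $I_s=\HH\otimes_{\C[Y]}\C_s$.

Let $\To\subset\Hom(Y,\R)$ be the interior of the Tits cone. We call $s\in T$ \textit{non-critical} if $v\circ s\in\To$ for some group homomorphism $v:\C^*\to\R$, continuous or not. We call it \textit{positive} if $v$ can also be chosen with $v(q)>0$. For example $s$ is positive when $\log|s|\in\To$, which is the natural domain of Satake parameters. In finite type every $s$ is positive. In affine type, $s$ is non-critical exactly when the null root does not take a root of unity as its value at $s$. In any type, the critical elements lie in a countable union of hypersurfaces. An involution of $\HH$ reduces the non-critical case to the positive case (Remark~\ref{rem:negative}).

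For positive $s$, the centralizer $G_s$ is a reductive group of finite dimension. It acts on the finite-dimensional space
\[V=\{N\in\g\mid \Ad(s)N=q^{-1}N\}.\]
The roots occurring in $V$ are those whose factor $1-q^{-1}e^{-\alpha}$ in the Gindikin-Karpelevich product vanishes at $s$. For $N\in V$, let $\Gamma_N$ be the component group of its stabilizer in $G_s$ and let
\[\B_N^s=\{gB\in\B\mid s\in gBg^{-1},\ N\in\Ad(g)\n\}.\]
A \textit{parameter} is a pair $(N,\rho)$, where $N\in V$ and $\rho$ is an irreducible representation of $\Gamma_N$ occurring in the complex homology $H_*(\B_N^s)$. It defines a vector space $E(N,\rho)=\Hom_{\Gamma_N}(\rho,H_*(\B_N^s))$ and a simple equivariant perverse sheaf $\IC(N,\rho)$ on $V$. We write $i_N$ for the inclusion of the point $N$ in $V$.

\bigskip

We prove four theorems. In the first three, $s$ is positive.

\medskip
\textbf{Theorem~\ref{thm:nil}}:
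Let $N\in V$. Then $\B_N^s$ is nonempty if and only if a $G_s$-conjugate of $N$ lies in a Levi subalgebra of finite type. These elements form finitely many $G_s$-orbits.

\medskip
\textbf{Theorem~\ref{thm:DL}}:
For every parameter, $E(N,\rho)$ is an $\HH$-module of finite length with a unique irreducible quotient $L(N,\rho)$. The map $(N,\rho)\mapsto L(N,\rho)$ is a bijection from the $G_s$-conjugacy classes of parameters onto the isomorphism classes of irreducible $\HH$-modules having a weight in $Ws$.

\medskip
\textbf{Theorem~\ref{thm:mult}}:
The principal series $I_t$, $t\in Ws$, have finite length, and
\begin{align*}
[E(N,\rho):L(N',\rho')]&=\sum_k\dim\Hom_{\Gamma_N}\big(\rho,H^k(i_N^!\IC(N',\rho'))\big),\\
[I_t:L(N',\rho')]&=\sum_k\dim H^k(i_0^!\IC(N',\rho')).
\end{align*}
Moreover the whole category of weight modules with weights in $Ws$ is described by the equivariant $\Ext$-algebra of the sheaves $\IC(N,\rho)$.

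\medskip
\textbf{Theorem~\ref{thm:kato}}:
Let $s\in T$ be arbitrary, critical or not. Let $\Pi_s$ be the basis of the system of real roots taking the value $1$ at $s$. Then $I_s$ is irreducible if and only if the following hold:
\begin{enumerate}
\item[(a)] no real root takes the value $q$ at $s$;
\item[(b)] the stabilizer of $s$ in $W$ is generated by the reflections $r_\beta$, $\beta\in\Pi_s$;
\item[(c)] the coroots $\beta^\vee$, $\beta\in\Pi_s$, are linearly independent, and each indecomposable block of the Kac-Moody matrix of $\Pi_s$ has finite type or size two.
\end{enumerate}

Theorem~\ref{thm:DL} is the Deligne-Langlands correspondence for $\mathbf G$, and Theorem~\ref{thm:mult} is the analogue of the $p$-adic Kazhdan-Lusztig formula. Outside finite and affine type, the closest earlier work is that of Auguste H\'ebert. He introduced the modules $I_s$ in \cite{H22}, and studied their submodules in \cite{H21} when $s$ is regular or satisfies (a). A $K$-theoretic construction of $\HH$ was given by Howard Garland and Ian Grojnowski in \cite{GG}.

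Conditions (a) and (b) form Shin-ichi Kato's criterion for reductive groups \cite{Kato}. It is shown in \cite{H22} that they are necessary in general and sufficient for matrices of size two; see also the preprint \cite{Hpre} on the general case. Condition (c) is automatic for non-critical $s$, but it cannot be omitted. If the Kac-Moody matrix is indecomposable, not of finite type and of size at least three, then $I_1$ is reducible. It even has uncountably many irreducible quotients (Proposition~\ref{prop:many}), so Theorem~\ref{thm:DL} does not extend as stated to critical $s$. We do not classify the irreducible modules with critical weights.

\medskip

Our main tool is the method of Victor Ginzburg and George Lusztig, which realizes a Hecke algebra as the $\Ext$-algebra of a semisimple complex \cite{CG}. It yields a classification by orbits only if there are finitely many orbits, and the description of the local systems rests on the Jacobson-Morozov theorem. In affine type both facts are inherited from a finite-dimensional Lie algebra (see \cite{Vas}, \cite{LY}). In indefinite type both fail on $V$, which can be any irreducible representation of a semisimple group. Theorem~\ref{thm:nil} restores them on the part of $V$ that the Hecke algebra sees. Its proof is a maximality argument inside the open Tits cone.

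\medskip

Section~\ref{sec:frame} fixes the notation. In Section~\ref{sec:loc} we complete $\HH$ along an orbit $Ws$. In Section~\ref{sec:nil} we study $\mathfrak{sl}_2$-triples and prove Theorem~\ref{thm:nil}. In Section~\ref{sec:springer} we compare $\B_N^s$ with the Springer fibres of a reductive group. In Section~\ref{sec:conv} we identify the completed algebra with a convolution algebra, and in Section~\ref{sec:proof} we deduce Theorems~\ref{thm:DL} and~\ref{thm:mult}. Section~\ref{sec:critical} deals with arbitrary $s$.

\section{General frameworks}\label{sec:frame}

\subsection{Root generating system and dual group}

The group $\mathbf G$ is given by a root generating system, as in \cite{H17}: a Kac-Moody matrix indexed by a finite set $I$, dual lattices $X$ and $Y$, a free family of simple roots in $X$ and a free family of simple coroots in $Y$. Since we work on the dual side, we write $\alpha_i\in Y$ for the simple \emph{coroots} of $\mathbf G$ and $\alpha_i^\vee\in X$ for its simple \emph{roots}. From now on ``root'' refers to $G$, the minimal complex Kac-Moody group with torus $T$ and simple roots $\alpha_i$ (see \cite{Kumar}, \cite{Marquis}). We write $\lambda(t)$ for the value of $\lambda\in Y$ at $t\in T$, and $\ft$ for the Lie algebra of $T$.

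The Weyl group $W$ acts faithfully on $Y$. We denote its simple reflections by $r_i$ and its length by $\ell$. Let $\Phi=\Phi_+\sqcup\Phi_-$ be the set of real roots. For $J\subset I$, let $\fp_J=\fl_J+\n$ be the standard parabolic subalgebra, with Levi factor $\fl_J$. The set $J$ has \textit{finite type} if $W_J=\langle r_j\mid j\in J\rangle$ is finite. A \textit{Levi subalgebra of finite type} is a subalgebra $w\fl_J$, with $w\in W$ and $J$ of finite type. It is the Lie algebra of a connected reductive subgroup $wL_Jw^{-1}$ of $G$ containing $T$.

Homology and sheaves have complex coefficients. Equivariant derived categories are those of \cite{BL}.

\subsection{The open Tits cone}

Let $\ft_\R=X\otimes\R$. An element $y\in\ft_\R$ is \textit{$J$-dominant} if $\alpha_j(y)\geq0$ for all $j\in J$, and \textit{dominant} if it is $I$-dominant. The Tits cone $\T$ is the set of $W$-conjugates of dominant elements. We use \cite[Proposition 3.12]{Kac}: the cone $\T$ is convex, each of its elements is negative on only finitely many positive roots, and the elements of its interior $\To$ have finite stabilizers. We fix a linear form $\hgt$ on $\ft_\R$ with $\hgt(\alpha_i^\vee)=1$ for all $i$.

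\begin{lemma}\label{lem:tits}
Let $\nu\in\To$ and $a\in\R$.

a) Only finitely many positive roots $\gamma$ satisfy $\gamma(\nu)\leq a$. In particular, the eigenspaces of $\ad\nu$ in $\g$ have finite dimension, the centralizer $\fl_\nu$ of $\nu$ is a Levi subalgebra of finite type, and $\{i\in I\mid\alpha_i(\nu)\leq0\}$ has finite type.

b) Only finitely many $y\in W\nu$ satisfy $\hgt(y)\geq a$.
\end{lemma}

\begin{proof}
Choose $\eta\in\ft_\R$ with $\alpha_i(\eta)=1$ for all $i$. For small $\varepsilon>0$ we have $\nu-\varepsilon\eta\in\T$. Hence $\gamma(\nu)\geq\varepsilon\gamma(\eta)$ for all but finitely many positive roots $\gamma$, which gives a). By induction on $\ell(w)$, the number $\hgt(\nu)-\hgt(w\nu)$ is the sum of the $\gamma(\nu)$ over the $\ell(w)$ roots $\gamma\in\Phi_+\cap w^{-1}\Phi_-$. By a), it tends to $+\infty$ with $\ell(w)$.
\end{proof}

For $\nu\in\To$ we denote by $L_\nu$ the connected reductive group with Lie algebra $\fl_\nu$.

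\subsection{The Iwahori-Hecke algebra}

The algebra $\HH$ is generated by $\C[Y]=\bigoplus_{\lambda\in Y}\C\theta_\lambda$ and by elements $T_i$, $i\in I$. These satisfy the braid relations and
\begin{equation}\label{eq:BL}
(T_i-q)(T_i+1)=0,\qquad T_i\theta_\lambda-\theta_{r_i\lambda}T_i=(q-1)\frac{\theta_\lambda-\theta_{r_i\lambda}}{1-\theta_{-\alpha_i}}.
\end{equation}
The $T_w\theta_\lambda$, for $w\in W$ and $\lambda\in Y$, form a basis of $\HH$.

For an $\HH$-module $M$ and $t\in T$, let $M_t$ be the generalized eigenspace of $\C[Y]$ for $t$. We call $M$ a \textit{weight module} if $M=\bigoplus_tM_t$. Let $\OO_s$ be the category of weight modules with weights in $Ws$. By \eqref{eq:BL}, $I_t$ belongs to $\OO_s$ for $t\in Ws$. An irreducible module with weight $t$ is a quotient of $I_t$, so it belongs to $\OO_s$ too.

\begin{remark}
By \cite{BKP} and \cite{BPGR}, the convolution algebra attached to an Iwahori subgroup of $\mathbf G$ is the subalgebra $\HH^+$ spanned by the $T_w\theta_\lambda$ with $\lambda\in Y^+$. Here $Y^+$ is the intersection of $Y$ with the Tits cone of $\mathbf G$. The monoid $Y^+$ generates the group $Y$, and \eqref{eq:BL} for $\lambda$ and $\mu$ implies \eqref{eq:BL} for $\lambda-\mu$. So the weight modules of $\HH$ are the same as the $\HH^+$-modules on which the $\theta_\lambda$ are locally finite and invertible. They have the same submodules over both algebras (compare \cite{H22}). Our theorems therefore apply to $\HH^+$ as well.
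\end{remark}

\begin{remark}\label{rem:negative}
Let $s$ be non-critical. After adding a small multiple of $\log|\cdot|$ to $v$, we have $v(q)\neq0$. If $v(q)<0$, then $-v$ shows that $s^{-1}$ is positive. The involution $\theta_\lambda\mapsto\theta_{-\lambda}$, $T_i\mapsto -qT_i^{-1}$ of $\HH$ exchanges $\OO_s$ and $\OO_{s^{-1}}$, and exchanges $I_s$ and $I_{s^{-1}}$.
\end{remark}

\subsection{Varieties attached to a positive element}\label{subsec:positive}

Let $s$ be positive. We normalize $v$ by $v(q)=1$ and set $x=v\circ s\in\To$. Replacing $s$ by a $W$-conjugate, we assume that $x$ is dominant.

The stabilizer $W_s$ of $s$ in $W$ fixes $x$, and a root taking the value $1$ at $s$ vanishes at $x$. By the Bruhat decomposition, $G_s$ is therefore the centralizer of $s$ in $L_x$. It is reductive, possibly disconnected, and $N_{G_s}(T)/T=W_s$. We denote its Lie algebra by $\g_s$. Since $\ad x=-1$ on $V$, the space $V$ has finite dimension and $V\cap\n=0$.

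For $w\in W$, set
\[B_w=G_s\cap wBw^{-1},\qquad V_w=V\cap w\n.\]
Then $B_w$ is a Borel subgroup of the identity component of $G_s$, and it stabilizes $V_w$. For $t=w^{-1}s$, the orbit $\B_t=G_s\cdot wB\simeq G_s/B_w$ depends only on $t$. Looking at the fixed points of $s$ in each Schubert cell, we get $\B^s=\bigsqcup_{t\in Ws}\B_t$. Let
\[\Vt_t=\{(gB,N)\in\B_t\times V\mid N\in\Ad(g)\n\}\simeq G_s\times_{B_w}V_w .\]
This variety is smooth, and the projection $\pi_t:\Vt_t\to V$ is projective. We have $\B_N^s=\bigsqcup_{t\in Ws}\pi_t^{-1}(N)$.

\section{Completion of $\HH$ along an orbit}\label{sec:loc}

In this section $s\in T$ is arbitrary. We replace $\HH$ by an algebra of operators on power series which has the same weight modules. This is a form of Lusztig's reduction to graded Hecke algebras \cite{Lu89}.

Let $R$ be the symmetric algebra of $Y\otimes\C$. Let $\Rh$ be its completion at the origin, $\m$ the maximal ideal of $\Rh$ and $\K$ its field of fractions. For each $t\in T$, the map $\theta_\lambda\mapsto\lambda(t)e^\lambda$ identifies $\Rh$ with the completion of $\C[Y]$ at $t$.

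Consider the space $\bigoplus_{t\in Ws}\K$, and let $1_t$ be the projection on the summand $t$. The field $\K$ acts by multiplication. An element $w\in W$ sends $f$ in the summand $t$ to $w(f)$ in the summand $wt$. The operators $w1_t$ are linearly independent over $\K$, and they span an algebra $\D$. An operator has \textit{leading term} $fw1_t$ if it differs from $fw1_t$ by a combination of the $w'1_t$ with $\ell(w')<\ell(w)$.

The algebra $\HH$ acts on this space by the Demazure-Lusztig formulas (see \cite{GKV}):
\[\theta_\lambda1_t=\lambda(t)e^\lambda1_t,\qquad T_i=-1+d_i(1-r_i),\qquad d_i=\frac{q-\theta_{-\alpha_i}}{1-\theta_{-\alpha_i}}.\]
For a real root $\beta$, let $\partial_\beta=\beta^{-1}(1-r_\beta)$. Define operators $\sigma_i$ by
\[\sigma_i1_t=\begin{cases}\partial_{\alpha_i}1_t&\text{if }\alpha_i(t)=1,\\ \alpha_ir_i1_t&\text{if }\alpha_i(t)=q,\\ r_i1_t&\text{otherwise.}\end{cases}\]
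If $\alpha_i(t)=1$, then $r_it=t$ and the expansion of $d_i$ at $t$ is a unit divided by $\alpha_i$. Otherwise $d_i$ is regular at $t$ and at $r_it$. Its expansion at $r_it$ is then a unit times $\alpha_i$ if $\alpha_i(t)=q$, and a unit if not. In all cases,
\begin{equation}\label{eq:Tsigma}
T_i1_t\in\Rh1_t+\Rh^\times\sigma_i1_t .
\end{equation}
Let $\Ah\subset\D$ be the subalgebra generated by the $\Rh1_t$ and the $\sigma_i1_t$. By \eqref{eq:Tsigma}, it is also generated by the $\Rh1_t$ and the $T_i1_t$.

For each $w\in W$, fix a reduced word $w=r_{i_1}\cdots r_{i_k}$ and set $\sigma_w=\sigma_{i_1}\cdots\sigma_{i_k}$. The roots $r_{i_1}\cdots r_{i_{j-1}}\alpha_{i_j}$ enumerate $\Phi_+\cap w\Phi_-$. Hence $\sigma_w1_t$ has leading term $\pm\kappa_{w,t}\,w1_t$, where
\begin{equation}\label{eq:kappa}
\kappa_{w,t}=\prod_{\substack{\beta\in\Phi_+\cap w\Phi_-\\ \beta(wt)=q^{-1}}}\beta\ \cdot\prod_{\substack{\beta\in\Phi_+\cap w\Phi_-\\ \beta(wt)=1}}\beta^{-1}.
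\end{equation}

We call an $\Ah$-module $M$ \textit{smooth} if $M=\bigoplus_t1_tM$ and each vector of $1_tM$ is killed by a power of $\m$.

\begin{lemma}\label{lem:loc}
a) Both $(T_w1_t)_{w\in W}$ and $(\sigma_w1_t)_{w\in W}$ are bases of the right $\Rh$-module $\Ah1_t$.

b) The category $\OO_s$ is equivalent to the category of smooth $\Ah$-modules, with $M_t=1_tM$. The module $I_t$ corresponds to $\Ah1_t/\Ah1_t\m$.
\end{lemma}

\begin{proof}
By \eqref{eq:Tsigma}, the leading terms of $T_w1_t$ and $\sigma_w1_t$ agree up to a unit of $\Rh$. In particular both families are free. Let $\Lambda_n=\bigoplus_{\ell(w)\leq n}T_w1_t\Rh\subset\Ah1_t$. By \eqref{eq:BL}, it is stable under left multiplication by $\C[Y]$.

We claim that it is stable under left multiplication by $f1_{t'}$, for $f\in\Rh$ and $t'\in Ws$. By the Chinese remainder theorem, there are $f_k\in\C[Y]$ that tend to $f$ in the completion at $t'$, and to $0$ in the completions at the points $wt\neq t'$ with $\ell(w)\leq n$. For some nonzero $\delta\in\Rh$, the module $\Lambda_n$ lies in the finitely generated module $\bigoplus_{\ell(w)\leq n}w1_t\delta^{-1}\Rh$. In the latter, $f_ka$ tends to $f1_{t'}a$ for every $a\in\Lambda_n$. By the Artin-Rees lemma, $\Lambda_n$ is closed and the induced topology is $\m$-adic. This proves the claim.

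Thus $\bigcup_n\Lambda_n$ is a left $\Ah$-module containing $1_t$, so it equals $\Ah1_t$. The matrix expressing the $\sigma_w1_t$ in the basis $(T_w1_t)$ is triangular with units on the diagonal. This proves a), and shows that $\Ah1_t=\HH\otimes_{\C[Y]}\Rh$.

Let $M\in\OO_s$. Let $1_t$ act on $M$ by projection on $M_t$, and let $\Rh$ act on $M_t$ as the completion of $\C[Y]$. For $m\in M_t$, the map $\Ah1_t\to M$, $h\otimes f\mapsto hfm$, is $\HH$-linear and kills $\Ah1_t\m^k$ for large $k$. By the approximation above, it commutes with all the $f1_{t'}$. As it sends $1_t$ to $m$, every relation between the generators of $\Ah$ holds on $m$. So $M$ is a smooth $\Ah$-module. Conversely, on a smooth $\Ah$-module $M$, we let $h\in\HH$ act on $1_tM$ by $h1_t$. These two constructions are inverse to each other, and the description of $I_t$ follows from a).
\end{proof}

\section{Graded triples and Proof of Theorem~\ref{thm:nil}}\label{sec:nil}

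From here to the end of Section~\ref{sec:proof}, $s$ is positive and we use the notation of Subsection~\ref{subsec:positive}. The goal of this section is the following theorem.

\begin{theorem}\label{thm:nil}
Let $N\in V$. Then $\B_N^s$ is nonempty if and only if a $G_s$-conjugate of $N$ lies in a Levi subalgebra of finite type. These elements form finitely many $G_s$-orbits.
\end{theorem}

Let $\fl$ be a Levi subalgebra of finite type, with group $L$. A \textit{graded triple} in $\fl$ is a triple $(N,h,N')$ of elements of $\fl$, possibly zero, such that
\[[h,N]=2N,\quad[h,N']=-2N',\quad[N,N']=h,\quad N\in V,\quad h\in\ft,\quad\Ad(s)N'=qN'.\]

\begin{lemma}\label{lem:triple}
a) Every element of $\fl\cap V$ is conjugate under $L\cap G_s$ to the first element of a graded triple in $\fl$.

b) Let $(N,h,N')$ be a graded triple in $\fl$ and $\nu=x+h/2$. Then $h$ is a real combination of the coroots of $\fl$, and $\nu$ commutes with the triple. Moreover $\nu$ is the midpoint of two elements of $Wx$. In particular $\nu\in\To$, and the triple lies in $\fl_\nu$.
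\end{lemma}

\begin{proof}
An element $N$ of $\fl\cap V$ satisfies $[x,N]=-N$, so it is nilpotent in $\fl$. By the graded Jacobson-Morozov theorem for reductive Lie algebras (see \cite[Section 2]{KL}), it belongs to an $\mathfrak{sl}_2$-triple with $\Ad(s)h=h$ and $\Ad(s)N'=qN'$. The element $h$ is semisimple in $\fl\cap\g_s$, so it can be conjugated into $\ft$ by $L\cap G_s$. This proves a).

In b), $h$ is the derivative of a cocharacter of the derived group of $L$. As $[x,N]=-N$ and $[x,N']=N'$, the element $\nu$ commutes with the triple. The Weyl element of the corresponding $\mathrm{SL}_2$ conjugates $x=\nu-h/2$ to $\nu+h/2$. Two elements of $\ft$ that are conjugate under $L$ are conjugate under its Weyl group. Hence $\nu+h/2\in Wx$, and $\nu\in\To$ by convexity.
\end{proof}

Let $\nu\in\To$. Choose a cocharacter $\chi\in X$ on which every root has the same sign as on $\nu$. Let $M_\nu=G_s\cap L_\nu$ be the centralizer of $\chi$ in $G_s$. Let $U_\nu$ be the group of $g\in G_s$ such that $\chi(z)g\chi(z)^{-1}\to1$ as $z\to0$, and let $P_\nu=M_\nu U_\nu$. Let $V_{\nu\geq0}$ (resp. $V_{\nu>0}$) be the sum of the eigenspaces of $\ad\nu$ in $V$ for the nonnegative (resp. positive) eigenvalues.

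\begin{lemma}\label{lem:open}
Let $(N,h,N')$ be a graded triple and $\nu=x+h/2$.

a) The orbit $P_\nu N$ is open in $V_{\nu\geq0}$, and $U_\nu N=N+V_{\nu>0}$.

b) The stabilizers of $N$ in $P_\nu$ and in $G_s$ have the same dimension.
\end{lemma}

\begin{proof}
For $a\in\R$, let $\g_a$ be the eigenspace of $\ad\nu$ for $a$. It is a finite-dimensional module over the triple, and it is stable under $\Ad(s)$. The element $h=2(\nu-x)$ acts by $2a$ on $\g_a\cap\g_s$ and by $2a+2$ on $\g_a\cap V$. By the representation theory of $\mathfrak{sl}_2$, the map $\ad N:\g_a\cap\g_s\to\g_a\cap V$ is surjective for $a\geq0$ and injective for $a<0$. Injectivity gives b). Surjectivity shows that $P_\nu N$ is open in $V_{\nu\geq0}$ and that $U_\nu N$ is open in $N+V_{\nu>0}$. The latter orbit is also closed, because $U_\nu$ is unipotent.
\end{proof}

\begin{proposition}\label{prop:JM}
If $\B_N^s\neq\emptyset$, then a $G_s$-conjugate of $N$ is the first element of a graded triple.
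\end{proposition}

\begin{proof}
Call \textit{frame} a tuple $(N_1,w,J,h)$ with the following properties:
\begin{enumerate}
\item $J$ has finite type, $w\in W$ and $N_1\in G_sN\cap w\fp_J$;
\item the component of $N_1$ in $w\fl_J$ and $h$ are the first two elements of a graded triple in $w\fl_J$;
\item the element $y=w^{-1}(x+h/2)$ is $J$-dominant.
\end{enumerate}
Any triple $(N_1,w,J)$ satisfying 1 gives rise to a frame. Indeed, by Lemma~\ref{lem:triple}~a) we obtain 2 by conjugating $N_1$ under $G_s\cap wL_Jw^{-1}$. We then obtain 3 by changing $w$ within $wW_J$. Since $\B_N^s\neq\emptyset$, there is a frame with $J=\emptyset$.

The element $y$ of a frame is the midpoint of two elements of $Wx$. By Lemma~\ref{lem:tits}~b), we can choose a frame for which $\hgt(y)$ is maximal. Let
\[K=\{i\in I\mid\alpha_i(y)\leq0\}.\]
Since $y\in\To$, the set $K$ has finite type by Lemma~\ref{lem:tits}~a). The triple of the frame commutes with $wy$, and $y$ is $J$-dominant, so this triple lies in $w\fl_{J\cap K}$. Hence $N_1\in w\fp_K$, and $y-w^{-1}x$ lies in the span $Q_K^\vee$ of the $\alpha_k^\vee$, $k\in K$.

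Let $(N_2,w_2,K,h_2)$ be a frame obtained from $(N_1,w,K)$, and let $y_2=w_2^{-1}(x+h_2/2)$. As $w_2\in wW_K$, we also have $y_2-w^{-1}x\in Q_K^\vee$. Thus $y_2-y\in Q_K^\vee$, and $\alpha_k(y_2-y)\geq0$ for all $k\in K$. The inverse of a Cartan matrix of finite type has nonnegative entries. So $y_2-y$ is a nonnegative combination of simple coroots, and $y_2=y$ by maximality.

It follows that $\alpha_i(y_2)$ is zero for $i\in K$ and positive for $i\notin K$. Set $\nu=w_2y_2=x+h_2/2$. Then $w_2\fl_K=\fl_\nu$ and $V\cap w_2\fp_K=V_{\nu\geq0}$. Hence $N_2\in N_0+V_{\nu>0}$, where $N_0$ is the first element of the triple of the second frame. By Lemma~\ref{lem:open}~a), $N_2$ is conjugate to $N_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
Proposition~\ref{prop:JM} gives one implication. For the other, Lemma~\ref{lem:triple} allows us to assume that $(N,h,N')$ is a graded triple in $w\fl_J$. Choose $w$ within $wW_J$ so that $w^{-1}h$ is $J$-dominant. Then $N\in w\n$, so $wB\in\B_N^s$.

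By Lemma~\ref{lem:open}~a), the orbit $G_sN$ contains a dense open subset of $V_{\nu\geq0}$. It is therefore determined by this subspace. As $V_{\nu\geq0}$ is a sum of weight spaces of $V$, there are finitely many possibilities.
\end{proof}

\section{Study of the varieties $\B_N^s$}\label{sec:springer}

We now reduce the homology of $\B_N^s$ to the case of a reductive group. The method is that of \cite{DLP} and \cite{Lu95}, which Proposition~\ref{prop:JM} makes available. We use the following result of \cite{DLP} (see also \cite[Section 4]{KL}). Let $L$ be a connected reductive group, $s\in L$ semisimple and $N$ a nilpotent element of its Lie algebra with $\Ad(s)N=q^{-1}N$. Then the variety of Borel subgroups of $L$ that contain $s$ and whose Lie algebra contains $N$ has no homology in odd degrees.

\begin{proposition}\label{prop:springer}
Let $N\in V$.

a) The homology of $\B_N^s$ vanishes in odd degrees.

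b) Let $(N,\rho)$ be a parameter. There exists $t\in Ws$ such that $\rho$ occurs in $H_*(\pi_t^{-1}(N))$ and $\pi_t(\Vt_t)\subset\overline{G_sN}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:JM}, we may assume that $(N,h,N')$ is a graded triple. Let $\nu=x+h/2$ and write $P=MU$ for $P_\nu=M_\nu U_\nu$. A subscript $N$ denotes the stabilizer of $N$. For $w\in W$, let $F_w=(M\cdot wB)\cap\B_N^s$. The orbit $L_\nu\cdot wB$ is the flag variety of $L_\nu$, and $M\cdot wB$ is a union of connected components of its $s$-fixed locus. So $F_w$ has no odd homology. As an $M_N$-variety, it depends only on $w\n\cap\fl_\nu$.

Each $\B_t$ is a finite union of $P$-orbits $\Omega=P\cdot wB$. The variety $\Omega\cap\B_N^s$ is the fibre over $N$ of the $P$-equivariant map
\[P\times_{P\cap B_w}(V_w\cap V_{\nu\geq0})\longrightarrow V_{\nu\geq0}.\]
The source is smooth and the orbit of $N$ is open, so this fibre is smooth. The cocharacter $\chi$ fixes $N$, commutes with $M$ and contracts $\Omega$ onto $M\cdot wB$. It therefore gives an $M_N$-equivariant deformation retraction of $\Omega\cap\B_N^s$ onto $F_w$.

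By Poincar\'e duality, the Borel-Moore homology of $\Omega\cap\B_N^s$ is thus concentrated in even degrees. As a representation of the finite group $\pi_0(M_N)$, it is isomorphic to $H^*(F_w)$. It is also isomorphic to $H_*(F_w)$, since this representation is defined over $\mathbb Q$. The long exact sequences of the stratification by $P$-orbits now give a). They also show that every irreducible $M_N$-submodule of $H_*(\B_N^s)$ occurs in some $H_*(F_w)$.

Let $(N,\rho)$ be a parameter, and choose $w$ with $\Hom_{M_N}(H_*(F_w),\rho)\neq0$. Let $\eta$ be a point of the open chamber of $w$. Replace $w$ by the element whose chamber contains $\nu+\varepsilon\eta$, for small $\varepsilon>0$. This does not change $w\n\cap\fl_\nu$, and it makes $w^{-1}\nu$ dominant. Then $U\subset B_w\subset P$ and $V_w\subset V_{\nu\geq0}$. For $t=w^{-1}s$, the map $\pi_t$ factors as
\[G_s\times_{B_w}V_w\longrightarrow G_s\times_PV_{\nu\geq0}\stackrel{\mu}{\longrightarrow}V .\]
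The fibre of the first map over the class of $(1,N)$ is $F_w$. By Lemma~\ref{lem:open}, the image of $\mu$ lies in $\overline{G_sN}$, and the source of $\mu$ has the same dimension as $G_sN$. Every orbit in $\mu^{-1}(G_sN)$ is therefore open. There is only one open orbit, that of $(1,N)$. Hence
\[\pi_t^{-1}(N)=G_{s,N}\times_{P_N}F_w,\]
where $P_N$ has finite index in $G_{s,N}$. Finally $P_N=M_NU_N$ and $U_N$ is connected. By Frobenius reciprocity, $\rho$ occurs in $H_*(\pi_t^{-1}(N))$.
\end{proof}

\section{The convolution algebra}\label{sec:conv}

For $t\in Ws$, let $\LL_t=\pi_{t*}\C$, an object of the $G_s$-equivariant derived category of $V$. In this section we compare $\Ah$ with the algebra
\[A=\bigoplus_{t,t'\in Ws}\Ext^*_{G_s}(\LL_t,\LL_{t'}).\]
The computation follows that of \cite{VV} for quivers.

We identify $H^*_{G_s}(\Vt_t)$ with $R$, in such a way that $f\in R$ restricts to $w(f)$ at the $T$-fixed point $(wB,0)$ whenever $w^{-1}s=t$. Cup product gives a map $R\to\Ext^*_{G_s}(\LL_t,\LL_t)$. The algebra $A$ acts on $\bigoplus_tH^*_{G_s}(V,\LL_t)=\bigoplus_tR$.

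\begin{proposition}\label{prop:conv}
This action identifies $A$ with the subspace $\bigoplus_{t\in Ws}\bigoplus_{w\in W}\sigma_w1_tR$ of $\Ah$.
\end{proposition}

\begin{proof}
Fix $t,t'\in Ws$ and let $\mathcal Z=\Vt_{t'}\times_V\Vt_t$. By \cite[Section 8.6]{CG} and its equivariant version \cite[Section 1]{VV}, the space $\Ext^*_{G_s}(\LL_t,\LL_{t'})$ is the equivariant Borel-Moore homology of $\mathcal Z$, and it acts by convolution.

Fix $w'$ with $w'^{-1}s=t'$. By the Bruhat decomposition of $G_s$, the $G_s$-orbits in $\B_{t'}\times\B_t$ are represented by the pairs $(w'B,w'uB)$, where $u\in W$ and $ut=t'$. Write $w=w'u$, and let $\mathcal Z_u$ be the part of $\mathcal Z$ above this orbit. It is a vector bundle over $G_s/(B_{w'}\cap B_w)$ with fibre $V_{w'}\cap V_w$. Its equivariant Borel-Moore homology is therefore free of rank one over $R$, and lies in even degrees. The two flags of a point of $\mathcal Z_u$ have relative position $u$ in $\B$. So the boundary of $\mathcal Z_u$ meets only the $\mathcal Z_{u'}$ with $\ell(u')<\ell(u)$. Hence the classes $[\overline{\mathcal Z_u}]$ form a basis of $\Ext^*_{G_s}(\LL_t,\LL_{t'})$ as a right $R$-module.

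As $V^T=0$, the $T$-fixed points of $\mathcal Z$ are isolated. For a $T$-module $F$, let $\eu(F)$ be the product of its weights. The localization formula shows that $[\overline{\mathcal Z_u}]$ acts by an element of $\D$ with leading term $c\,u1_t$, where
\[w'(c)=\frac{\eu(T_{(w'B,0)}\Vt_{t'})}{\eu(T_{(w'B,wB,0)}\mathcal Z_u)}=\frac{\eu\big(V_{w'}/(V_{w'}\cap V_w)\big)}{\eu\big(\mathrm{Lie}\,B_{w'}/\mathrm{Lie}\,(B_{w'}\cap B_w)\big)}.\]
The weights in the numerator are the roots $\gamma\in w'\Phi_+\cap w\Phi_-$ with $\gamma(s)=q^{-1}$. Those in the denominator are the roots of the same set with $\gamma(s)=1$. By \eqref{eq:kappa}, $c=\kappa_{u,t}$. In particular $A$ acts faithfully.

Take $u=r_i$. If $\alpha_i(t)\neq1$, then $B_w=B_{w'}$, so $\mathcal Z_u$ is closed. Its class acts by $\kappa_{r_i,t}r_i1_t=\sigma_i1_t$. If $\alpha_i(t)=1$, then $t'=t$, and $V_w=V_{w'}$ is stable under the parabolic subgroup $Q$ generated by $B_w$ and $B_{w'}$. The class $[\overline{\mathcal Z_u}]$ acts by push-forward and pull-back along the $\mathbb P^1$-bundle $\Vt_t\to G_s\times_QV_w$, that is, by $\pm\partial_{\alpha_i}1_t$.

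So $A$ contains every $\sigma_i1_t$, and hence every $\sigma_u1_t$. Up to sign, $\sigma_u1_t$ and $[\overline{\mathcal Z_u}]$ have the same leading term. The $\sigma_u1_t$ with $ut=t'$ therefore form another basis.
\end{proof}

By Lemma~\ref{lem:loc}~a), we get $\Ah1_t=A1_t\otimes_R\Rh$. Define smooth $A$-modules as for $\Ah$. The argument of Lemma~\ref{lem:loc}~b), with the $f_k$ taken in $R$, shows that the action of $A$ on a smooth module extends uniquely to a smooth action of $\Ah$. Thus $\OO_s$ is the category of smooth $A$-modules, and
\begin{equation}\label{eq:principal}
I_t=A1_t\otimes_R\C .
\end{equation}

\section{Proof of Theorems~\ref{thm:DL} and~\ref{thm:mult}}\label{sec:proof}

By the decomposition theorem, each $\LL_t$ is a direct sum of shifts of simple equivariant perverse sheaves. We first determine which ones occur.

\begin{lemma}\label{lem:summands}
A simple equivariant perverse sheaf occurs in some $\LL_t$ if and only if it is $\IC(N,\rho)$ for a parameter $(N,\rho)$.
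\end{lemma}

\begin{proof}
Since $\Vt_t$ is smooth and $\pi_t$ is proper, we have, up to an even shift and a change of sign of the degrees,
\begin{equation}\label{eq:costalk}
H^*(i_N^!\LL_t)=H_*(\pi_t^{-1}(N)).
\end{equation}
By Theorem~\ref{thm:nil}, the support of $\LL_t$ is a finite union of orbits. So each simple summand is the intersection complex of an irreducible local system $\rho$ on an orbit $G_sN$. By \eqref{eq:costalk}, $(N,\rho)$ is a parameter.

Conversely, let $(N,\rho)$ be a parameter and take $t$ as in Proposition~\ref{prop:springer}~b). Some simple summand of $\LL_t$ has $\rho$ in its costalk at $N$. Its support contains $N$ and lies in $\overline{G_sN}$, so this summand is $\IC(N,\rho)$.
\end{proof}

Let $\Xi$ be the finite set of conjugacy classes of parameters. For $\phi=(N,\rho)\in\Xi$, write $\IC_\phi=\IC(N,\rho)$. Let
\[\mathcal E=\bigoplus_{\phi,\psi\in\Xi}\Ext^*_{G_s}(\IC_\phi,\IC_\psi).\]
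This algebra is graded in nonnegative degrees. Its part of degree zero is $\bigoplus_\phi\C e_\phi$, where $e_\phi$ is the identity of $\IC_\phi$. Let $\mathcal E_+$ be its part of positive degree. By choosing a copy of $\IC_\phi$ in some $\LL_t$, we also regard $e_\phi$ as an idempotent of $A$.

\begin{lemma}\label{lem:morita}
The functor $M\mapsto\bigoplus_\phi e_\phi M$ is an equivalence from $\OO_s$ to the category of $\mathcal E$-modules in which each vector is killed by a power of $\mathcal E_+$. The irreducible objects of $\OO_s$ are modules $L_\phi$, $\phi\in\Xi$, with $\dim e_\psi L_\phi=\delta_{\phi\psi}$. If $M\in\OO_s$ and all the $e_\phi M$ have finite dimension, then $M$ has finite length and $[M:L_\phi]=\dim e_\phi M$.
\end{lemma}

\begin{proof}
Up to shifts, each $\LL_t$ is a finite sum of sheaves $\IC_\phi$, and each $\IC_\phi$ is a summand of some $\LL_t$. So the functor is a Morita equivalence from the $A$-modules with $M=\bigoplus_t1_tM$ to the $\mathcal E$-modules. It is linear over $Z=H^*_{G_s}(\mathrm{pt})=R^{W_s}$.

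Let $Z_+$ be the augmentation ideal of $Z$. Since $R$ is finite over $Z$, a module is smooth exactly when $Z_+$ acts locally nilpotently. By Proposition~\ref{prop:conv}, $\mathcal E$ is finite over $Z$, so a power of $\mathcal E_+$ lies in $Z_+\mathcal E$. This gives the equivalence. The ideal $\mathcal E_+$ kills the irreducible objects, and the other assertions follow from $\mathcal E/\mathcal E_+=\bigoplus_\phi\C e_\phi$.
\end{proof}

By \eqref{eq:costalk}, the algebra $A$ acts on $H_*(\B_N^s)=\bigoplus_tH^*(i_N^!\LL_t)$, and this action commutes with $\Gamma_N$. The module is smooth, because each summand is graded and of finite dimension. In this way $E(N,\rho)$ becomes an object of $\OO_s$, and
\begin{equation}\label{eq:eE}
e_\phi E(N,\rho)=\Hom_{\Gamma_N}\big(\rho,H^*(i_N^!\IC_\phi)\big).
\end{equation}

\begin{theorem}\label{thm:DL}
For every parameter, $E(N,\rho)$ is an $\HH$-module of finite length with a unique irreducible quotient $L(N,\rho)$. The map $(N,\rho)\mapsto L(N,\rho)$ is a bijection from $\Xi$ onto the set of isomorphism classes of irreducible $\HH$-modules having a weight in $Ws$.
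\end{theorem}

\begin{proof}
The length is finite by \eqref{eq:eE} and Lemma~\ref{lem:morita}. Let $\phi=(N,\rho)$. By the same lemma, it remains to show that the largest semisimple quotient of $E(N,\rho)$ is $L_\phi$. The functor $i_N^!$ gives an $A$-linear map
\[p:Ae_\phi=\bigoplus_t\Ext^*_{G_s}(\IC_\phi,\LL_t)\longrightarrow E(N,\rho).\]
As $\Hom_A(Ae_\phi,L_\psi)=e_\phi L_\psi$ and $E(N,\rho)\neq0$, it suffices to prove that $p$ is surjective. We use a parity argument, as in \cite[Section 2]{JMW}; see also \cite{SKato}.

By Proposition~\ref{prop:springer}~a), the stalks and costalks of $\LL_t$ vanish in odd degrees. The same holds for a suitable shift $\mathcal K$ of $\IC_\phi$. The equivariant cohomology of an orbit with coefficients in an equivariant local system also vanishes in odd degrees. Let $j$ be the inclusion of any orbit. It follows that $j^*\mathcal K$ and $j^!\LL_t$ are direct sums of evenly shifted local systems, and that $\Ext^*_{G_s}(j^*\mathcal K,j^!\LL_t)$ lies in even degrees.

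The support $\overline{G_sN}$ of $\mathcal K$ is a finite union of orbits. The long exact sequences attached to this stratification therefore split into short exact ones. In particular, for the inclusion $j$ of the open stratum $G_sN$, the restriction map
\[\Ext^*_{G_s}(\mathcal K,\LL_t)\longrightarrow\Ext^*_{G_s}(j^*\mathcal K,j^!\LL_t)\]
is surjective. Since $j^!\LL_t$ is a sum of shifted local systems, the right side maps onto $\Hom_{\Gamma_N}(\rho,H^*(i_N^!\LL_t))$. So $p$ is surjective.
\end{proof}

\begin{theorem}\label{thm:mult}
The category $\OO_s$ is equivalent to the category of $\mathcal E$-modules in which each vector is killed by a power of $\mathcal E_+$. The principal series $I_t$, $t\in Ws$, have finite length. For all parameters $(N,\rho)$ and $(N',\rho')$,
\begin{align*}
[E(N,\rho):L(N',\rho')]&=\sum_k\dim\Hom_{\Gamma_N}\big(\rho,H^k(i_N^!\IC(N',\rho'))\big),\\
[I_t:L(N',\rho')]&=\sum_k\dim H^k(i_0^!\IC(N',\rho')).
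\end{align*}
\end{theorem}

\begin{proof}
The equivalence and the first formula follow from Lemma~\ref{lem:morita} and \eqref{eq:eE}. Let $\phi=(N',\rho')$. The right $R$-module $e_\phi A1_t$ is a graded summand of a free module of finite rank, so it is free. By \eqref{eq:principal}, its rank is $\dim e_\phi I_t$. In particular $I_t$ has finite length.

This rank does not depend on $t$. Indeed, if $r_it\neq t$, then $\alpha_i(t)\neq1$, and right multiplication by $\sigma_i$ gives injective $Z$-linear maps in both directions between $e_\phi A1_t$ and $e_\phi A1_{r_it}$. These modules thus have the same rank over $Z$, hence over $R$.

Take $t=s$. Since $V\cap\n=0$, the variety $\Vt_s$ is $G_s/(G_s\cap B)$ and it maps to $0$. By adjunction, $e_\phi A1_s=H^*_T(i_0^!\IC_\phi)$ up to a shift. The cohomology of $i_0^!\IC_\phi$ lies in degrees of one parity. So this $R$-module has rank $\dim H^*(i_0^!\IC_\phi)$.
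\end{proof}

\begin{example}
Let $I=J\sqcup\{0\}$, where $J$ has finite type and $0$ is joined to every vertex of $J$. Take $s$ with $\alpha_0(s)=q$ and $\alpha_j(s)=1$ for $j\in J$. Then $s$ is positive and $G_s=L_J$. A root vector $N$ for $-\alpha_0$ is a highest weight vector of regular weight in $V$. So $\overline{G_sN}$ is the cone over the flag variety of $L_J$, and $\pi_{r_0s}$ is its standard resolution. The stalk of the intersection complex at the vertex is the primitive cohomology of this flag variety. Hence the multiplicity of $L(N,1)$ in $I_s$ is the largest coefficient of $\sum_{w\in W_J}z^{\ell(w)}$.
\end{example}

\section{Study of critical elements and Proof of Theorem~\ref{thm:kato}}\label{sec:critical}

In this section $s\in T$ is arbitrary, and we use only Section~\ref{sec:loc}. Let $W_s$ be the stabilizer of $s$ in $W$. Let $\Phi_s=\{\beta\in\Phi\mid\beta(s)=1\}$ and $\Phi_s^+=\Phi_s\cap\Phi_+$. Let $W_s^\circ\subset W_s$ be generated by the $r_\beta$, $\beta\in\Phi_s$. The basis $\Pi_s$ is the set of $\beta\in\Phi_s^+$ such that $r_\beta$ permutes $\Phi_s^+\setminus\{\beta\}$. It may be infinite. By \cite{Dyer}, $W_s^\circ$ is a Coxeter group on the $r_\beta$, $\beta\in\Pi_s$, and the length of $u\in W_s^\circ$ is $|\Phi_s^+\cap u^{-1}\Phi_-|$. This group is the Weyl group of the Kac-Moody matrix $C_s=(\gamma(\beta^\vee))_{\beta,\gamma\in\Pi_s}$.

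\begin{lemma}\label{lem:H2}
The cohomology ring of the flag variety of a Kac-Moody matrix is generated by $H^2$ if and only if each indecomposable block has finite type or size two.
\end{lemma}

\begin{proof}
By the K\"unneth formula, we may assume that the matrix is indecomposable. In finite type the ring is generated by $H^2$, by Borel's theorem. In size two and infinite type, the flag variety is a $\mathbb P^1$-bundle over a partial flag variety with one cell in each dimension. The powers of an ample class span the cohomology of the latter, so the ring is again generated by $H^2$.

Suppose now that the size is at least three and that the type is not finite. If the Weyl group is not affine, it has exponential growth \cite{Harpe}. The Betti numbers then grow exponentially, so the ring is not finitely generated. Suppose that the Weyl group is affine. By the Chevalley formula, conjugating the matrix by a positive diagonal matrix changes the action of $H^2$ only by a rescaling of the Schubert basis. So we may assume that the matrix is untwisted affine. The flag variety is then homotopy equivalent to $\Omega K\times K/T_K$, where $K$ is a simply connected compact simple group of rank $n\geq2$ with maximal torus $T_K$ \cite{PS}. The ring $H^*(\Omega K)$ is polynomial on $n$ generators, and only one of them has degree $2$.
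\end{proof}

\begin{theorem}\label{thm:kato}
The module $I_s$ is irreducible if and only if the following hold:
\begin{enumerate}
\item[(a)] no real root takes the value $q$ at $s$;
\item[(b)] $W_s=W_s^\circ$;
\item[(c)] the $\beta^\vee$, $\beta\in\Pi_s$, are linearly independent, and each indecomposable block of $C_s$ has finite type or size two.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\alpha_i(t)=1$, then $r_it=t$. If $\alpha_i(t)\notin\{1,q,q^{-1}\}$, then $r_i1_t$ and $r_i1_{r_it}$ belong to $\Ah$ and are inverse to each other. In both cases $I_t\simeq I_{r_it}$, and $M_t\simeq M_{r_it}$ for all $M\in\OO_s$.

Suppose that (a) fails. Applying simple reflections to $s$, we reach a first $t$ such that $\alpha_i(t)=q^{\pm1}$ for some $i$. Then $I_s\simeq I_t$. The module $I_t$ is induced from a two-dimensional module over the subalgebra generated by $\C[Y]$ and $T_i$. That module has a one-dimensional quotient, and $\HH$ is free over this subalgebra. So $I_s$ is reducible.

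Assume (a) from now on. Every nonzero submodule of $I_s$ then contains an eigenvector of $\C[Y]$ of weight $s$. The space of these eigenvectors is $\End_\HH(I_s)$, and Schur's lemma holds because $I_s$ has countable dimension. So $I_s$ is irreducible if and only if this space is a line (this step is also in \cite{H22}).

By Lemma~\ref{lem:loc}, the $\sigma_u1_s$, $u\in W_s$, give a basis of $(I_s)_s$. Each factor of $\sigma_u1_s$ is some $r_i$ or some $\partial_{\alpha_i}$. Move the factors $r_i$ to the left, starting from the right end. At each stage, the product $z$ of the factors already moved satisfies $z\Phi_s^+\subset\Phi_+$, because a factor $r_i$ occurs only when $z^{-1}\alpha_i\notin\Phi_s$. When a factor $\partial_{\alpha_i}$ occurs, we have $\partial_{\alpha_i}z=z\partial_\beta$, where $\beta=z^{-1}\alpha_i$ lies in $\Pi_s$. In the end,
\[\sigma_u1_s=z\,\partial_{\beta_1}\cdots\partial_{\beta_k}1_s,\qquad u=z\,r_{\beta_1}\cdots r_{\beta_k},\]
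where $z$ belongs to the stabilizer $R_s$ of $\Phi_s^+$ in $W_s$. Since $k=|\Phi_s^+\cap u^{-1}\Phi_-|$, the word $r_{\beta_1}\cdots r_{\beta_k}$ is reduced in $W_s^\circ$. The $\partial_\beta$ satisfy the braid relations, so $\partial_u$ is well defined for $u\in W_s^\circ$. Therefore
\[(I_s)_s=\bigoplus_{z\in R_s}z\mathsf H,\qquad\mathsf H=\bigoplus_{u\in W_s^\circ}\C\,\partial_u .\]
Each $z\in R_s$ is an eigenvector. As $W_s=R_s\ltimes W_s^\circ$, condition (b) is necessary. We now assume it.

From $\lambda\partial_\beta=\partial_\beta\,r_\beta(\lambda)+\lambda(\beta^\vee)$ and $\partial_\beta^2=0$, we see that $\lambda\in Y\subset R$ acts on $\mathsf H$ by
\begin{equation}\label{eq:chevalley}
\lambda\cdot\partial_u=\sum_\gamma\lambda(\gamma^\vee)\,\partial_{r_\gamma u}.
\end{equation}
The sum is over the $\gamma\in\Phi_s^+$ such that $r_\gamma u$ has length one less than $u$ in $W_s^\circ$. A linear relation $\sum_\beta c_\beta\beta^\vee=0$ gives a second eigenvector $\sum_\beta c_\beta\partial_\beta$. So the independence of the $\beta^\vee$ is necessary.

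Suppose that they are independent. Then $\Pi_s$ is finite. Let $\B'$ be the flag variety of $C_s$. Formula \eqref{eq:chevalley} is the Chevalley formula \cite{KK}. It identifies $\mathsf H$ with $H_*(\B')$, on which $Y\otimes\C$ acts by cap product through a surjection onto $H^2(\B')$. The space of eigenvectors is thus the graded dual of $H^*(\B')/H^2(\B')H^*(\B')$. It is a line exactly when $H^2(\B')$ generates $H^*(\B')$, and Lemma~\ref{lem:H2} completes the proof.
\end{proof}

For instance, take $s=1$ and a matrix of size three whose entries off the diagonal are at most $-2$. Then $H^6(\B)$ has dimension $12$, whereas the cubic polynomials in $H^2(\B)$ form a space of dimension $10$. So $I_1$ is reducible although (a) and (b) hold.

For $s=1$ we have $V=0$ and $G_s=G$, so the recipe of Theorem~\ref{thm:DL} would give a single parameter. The last result shows how far this is from the truth.

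\begin{proposition}\label{prop:many}
Suppose that the Kac-Moody matrix is indecomposable, not of finite type and of size at least three. Then $I_1$ has uncountably many pairwise non-isomorphic irreducible quotients.
\end{proposition}

\begin{proof}
By the proof above, $I_1=H_*(\B)$. The transposes of the $\partial_{\alpha_i}$ are the usual divided differences $\partial_i$ on $H^*(\B)$ \cite{KK}. They satisfy $\partial_i(ab)=\partial_i(a)b+r_i(a)\partial_i(b)$, where $r_i=1-\alpha_i\partial_i$. No nonzero class of positive degree is killed by all of them.

By Lemma~\ref{lem:H2}, there are $d\geq2$ and a nonzero $\xi\in H_{2d}(\B)$ that vanishes on all products of two classes of positive degree. It is an eigenvector, so some $\varphi\in\End_\HH(I_1)$ sends the generator to $\xi$. The transpose $\varphi^*$ has degree $-2d$ and commutes with the $\partial_i$ and the $r_i$. For homogeneous $a$ and $b$, set
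\[D(a,b)=\varphi^*(ab)-\varphi^*(a)b-a\varphi^*(b).\]
If $\deg a+\deg b\leq2d$, then $D(a,b)=0$ by the choice of $\xi$. In general $\partial_iD(a,b)=D(\partial_ia,b)+D(r_ia,\partial_ib)$, so $D=0$ by induction on the degree. Thus $\varphi^*$ is a derivation. Choosing $a\in H^{2d}(\B)$ with $\xi(a)=1$, we get $(\varphi^*)^n(a^n)=n!$. So no power of $\varphi$ kills the generator.

Since $\varphi$ raises degrees, it follows that the generator is not in the image of $\varphi-c$, for any $c\in\C^*$. The cyclic module $I_1/(\varphi-c)I_1$ therefore has an irreducible quotient $L_c$, and $c$ is an eigenvalue of $\varphi$ on $\Hom_\HH(I_1,L_c)$. This space has countable dimension, so $\varphi$ has only countably many eigenvalues on it. Each isomorphism class thus contains $L_c$ for only countably many $c$.
\end{proof}

\end{document}
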